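\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ks}{\kappa_{\star}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eqdef}{\overset{\text{def}}{=}}
\newcommand{\E}[1]{\mathbf{E}\left[#1\right]}
\newcommand{\Prob}[1]{\mathbf{P}\left(#1\right)}
\newcommand{\Tr}[1]{\mathbf{Tr}\left(#1\right)}
\newcommand{\dotprod}[1]{\langle #1\rangle}
\newcommand{\nnz}{\mathrm{nnz}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Optimal Diagonal Preconditioners are\\ Almost as Cheap to Find as to Use}
\author{Claude}
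\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\ks$ be the smallest condition number to which a positive definite matrix $A$ can be brought by diagonal scaling. We give a randomized method that finds a scaling with condition number at most $(1+\eps)\ks$ using $\Ot(\sqrt{\ks}/\eps^5)$ products with $A$. We also prove that $\Omega(\sqrt{\ks})$ products are necessary for any constant factor approximation. This settles the complexity of optimal diagonal preconditioning at fixed accuracy, up to logarithmic factors. The best previous bound known to us is $\Ot(\ks^{3/2})$. It follows that $Ax=y$ can be solved in time $\Ot(\nnz(A)\sqrt{\ks})$, as if the optimal scaling had been supplied with the input, whereas Jacobi scaling guarantees $\Ot(\nnz(A)\ks)$. The same method computes nearly optimal block diagonal and Kronecker product preconditioners, and two-sided scalings of nonsymmetric matrices. It resembles the adaptive randomized inversion method of Gower and Richt\'arik, in which an approximate inverse is kept in factored form and every sketch is drawn through the current factor. We pass such a sketch through two polynomial filters and update the factor multiplicatively. A potential then decreases linearly in expectation, at a rate that depends only logarithmically on the dimension and on the conditioning of $A$.
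\end{abstract}

\section{Introduction}

Rescaling the variables is the cheapest form of preconditioning, and it is a routine first step in solving a linear system or an optimization problem. For a positive definite $A\in\R^{n\times n}$, the most it can achieve is the condition number
\begin{equation}\label{eq:intro}
\ks=\inf\left\{\kappa(L^TAL)\;:\;L\text{ diagonal and invertible}\right\}.
\end{equation}
Given a minimizer, the conjugate gradient method solves $Ax=y$ to accuracy $\zeta$ with $O(\sqrt{\ks}\log(1/\zeta))$ products with $A$.

Problem \eqref{eq:intro} has been studied since the 1950s~\cite{FS55}, but the known ways of solving it cost more than they save on a single system. Jacobi scaling, which makes the diagonal constant, is almost free but can leave a condition number of order $\ks^2$. The fastest algorithm with a constant factor guarantee needs about $\ks^{3/2}$ products~\cite{JLMSST23}. This leaves the following question open.
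\begin{quote}
\emph{Can a nearly optimal scaling be found with about $\sqrt{\ks}$ products, the cost of using it once?}
\end{quote}
We show that it can, and that no method does better by more than logarithmic factors.

The difficulty is a circular one. To improve a scaling we need information about the bottom of the spectrum, and this information is cheap only once the scaling is good. Gower and Richt\'arik~\cite{GR16} met the same circle in randomized matrix inversion, where the ideal distribution of the sketch depends on the unknown inverse. They resolved it by letting the current iterate shape the next sketch. Our method does likewise for preconditioners with a prescribed structure.

\subsection{Outline}
Section~\ref{sec:contrib} lists the results. Section~\ref{sec:setting} recalls adaptive sketching and defines the structures we allow. The method is described in Section~\ref{sec:method} and analyzed in Section~\ref{sec:conv}. In Section~\ref{sec:cases} we specialize it to diagonal, block diagonal, Kronecker and two-sided preconditioners. Section~\ref{sec:lower} proves the lower bound. A fact on polynomial approximation is left to the Appendix.

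\subsection{Notation}
We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_F$ for the Frobenius norm, $\|\cdot\|_*$ for the nuclear norm, and $\dotprod{X,Y}\eqdef\Tr{X^TY}$. The condition number is $\kappa(M)\eqdef\|M\|\|M^{-1}\|$, and $\nnz(M)$ is the number of nonzero entries of $M$. Scalar functions act on symmetric matrices through their eigenvalues. A \emph{product} is one evaluation of $x\mapsto Ax$. The symbol $\Ot$ hides powers of the logarithms of the dimension, the condition numbers involved, the accuracy parameters and the failure probability. Arithmetic is exact, and an eigendecomposition of a $b\times b$ matrix is charged $O(b^3)$ operations.

\subsection{Previous work}
Optimal scalings were studied by Forsythe and Straus~\cite{FS55} and Bauer~\cite{Bauer63}. Van der Sluis~\cite{vdS69} showed that Jacobi scaling has condition number at most $s\ks$ when each row has at most $s$ nonzeros; see~\cite{Demmel23} for blocks. It is therefore adequate for very sparse matrices. Jambulapati, Li, Musco, Shiragur, Sidford and Tian~\cite{JLMSST23} proved the dimension-free bound $\ks^2$ and showed that its order can be attained.

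Problem \eqref{eq:intro} can be solved by semidefinite programming~\cite{BM94,QGHYZ}, at a cost that exceeds that of dense inversion. The work closest to ours is~\cite{JLMSST23}, which uses matrix multiplicative weights and a packing solver to obtain a $(1+\eps)$-optimal scaling in time $\Ot(\nnz(A)\ks^{3/2}\,\mathrm{poly}(1/\eps))$. Gradient methods that learn a scaling as they run have rates governed by $\sqrt n\,\ks$~\cite{KPSH23} or, asymptotically, by $\ks$~\cite{GCYU}. Random probes have also been used to equilibrate matrices~\cite{DB17} and to fit factored preconditioners by multiplicative updates~\cite{Li18}, with objectives other than the condition number.

Several of our tools are borrowed. Convexity of singular value functions along exponential rescalings appears in~\cite{SO90}. Optimization over matrix groups is developed in~\cite{BFGOWW19}. Do\u{g}an, Erg\"ur and Tsigaridas~\cite{DET25} observed that preconditioning over such groups is geodesically convex, and analyzed first order methods for the Frobenius condition number. Steepest descent in the maximum norm, as a way of avoiding powers of the dimension, is familiar from flow algorithms~\cite{Sherman13,KLOS14}. Sketching a matrix function through its square root is standard in semidefinite programming~\cite{AK07}.

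\section{Contributions}\label{sec:contrib}

\subsection{New algorithm}
Our method, \emph{sketch-and-rescale}, tries to move the spectrum of $M=L^TAL$ into a window $[1/\kappa,1]$. It applies two polynomials in $M$ to a thin Gaussian matrix. One keeps the part of the spectrum above the window, and the other keeps the part below it. In the diagonal case the update is essentially as follows: decrease $L_{ii}$ slightly if row $i$ of the first sketch is longer than row $i$ of the second, and increase it otherwise.

\subsection{Complexity: upper bounds}
Two facts give the bounds in Table~\ref{tab:main}. First, a polylogarithmic number of iterations suffices. Second, the degree of the polynomials is determined by the target $\kappa$, and apart from logarithms it does not depend on the condition number of the current iterate. The method never solves a linear system with a badly scaled matrix.

\begin{table}[h]
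\centering\small
\begin{tabular}{|l|c|c|c|}
\hline
Task & Previous & This paper & Reference\\
\hline
Find a diagonal scaling & $\Ot(\ks^{3/2})$ \cite{JLMSST23} & $\Ot(\sqrt{\ks})$ and $\Omega(\sqrt{\ks})$ & Thms.~\ref{thm:main}, \ref{thm:lower}\\
Solve $Ax=y$ & $\Ot(\ks)$ (Jacobi) & $\Ot(\sqrt{\ks})$ & Cor.~\ref{cor:solve}\\
Find blocks of size $b$ & & $\Ot(b\sqrt{\ks})$ & Sec.~\ref{sec:block}\\
Find factors of sizes $n_1,\dots,n_r$ & & $\Ot(\sum_j n_j\sqrt{\ks})$ & Sec.~\ref{sec:kron}\\
Scale a nonsymmetric matrix & & $\Ot(\ks)$ & Sec.~\ref{sec:two}\\
\hline
\end{tabular}
\caption{\footnotesize Number of products at fixed accuracy. In each row, $\ks$ is the optimal condition number within the structure concerned. In the last row, the optimum is over scalings of condition number at most $K$, and the cost is polylogarithmic in $K$.}
\label{tab:main}
\end{table}

\subsection{Complexity: lower bound}
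One might hope to find a good scaling without looking at the bottom of the spectrum at all. Theorem~\ref{thm:lower} rules this out. It applies to adaptive randomized algorithms that only have to output the scaling, with no certificate and no estimate of $\ks$.

\section{Adaptive Sketching with Structure}\label{sec:setting}

\subsection{Sketching through the factor}
The AdaRBFGS method of~\cite{GR16} stores an approximation $X=LL^T$ of $A^{-1}$. It draws a thin matrix $\tilde S$ from a fixed distribution, probes $A$ along $S=L\tilde S$, and multiplies $L$ on the right by a correction. The correction depends on $A$ only through
\[
M=L^TAL .
\]
Each iteration thus works on an already preconditioned matrix, and the one-step rate proved in~\cite{GR16} is $1-\lambda_{\min}(M)/\Tr{M}$.

Our method has a similar design. However, the BFGS correction fills in $L$, and it steers $M$ towards the identity, which a structured factor cannot reach. We will instead take corrections from a group, and use the sketch only to locate the eigenvalues that lie outside a target window.

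\subsection{Structures}
\begin{definition}\label{def:structure}
A \emph{structure} is a group $\cG$ of invertible $n\times n$ matrices together with a linear space $\cH$ of symmetric matrices, such that $I\in\cH$, $e^H\in\cG$ for all $H\in\cH$, and $\log(LL^T)\in\cH$ for all $L\in\cG$. For symmetric $G$, define the seminorm
\[
\|G\|_{\cH}\eqdef\max\left\{\dotprod{G,H}\;:\;H\in\cH,\ \|H\|\le1\right\}\;\le\;\|G\|_* .
\]
The structure has \emph{sketch dimension} $b\ge1$ if, for every $W\succeq0$, every $q\ge1$ and every matrix $U$ with $q$ independent $\mathcal N(0,W)$ columns,
\begin{equation}\label{eq:b}
\E{\left\|\tfrac1qUU^T-W\right\|_{\cH}}\le\sqrt{3b/q}\;\Tr{W}.
\end{equation}
\end{definition}

The reader may keep in mind the diagonal matrices. There $\|G\|_{\cH}=\sum_i|G_{ii}|$ and, by Proposition~\ref{prop:block}, $b=1$.

\subsection{The problem}
Let $A$ be symmetric and invertible, but not necessarily definite. We assume that it is normalized so that, for a known $K\ge2$,
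\begin{equation}\label{eq:normal}
\|A\|\le1,\qquad\|A^{-1}\|\le K .
\end{equation}
Only $\log K$ enters our bounds, and Corollary~\ref{cor:solve} removes the assumption for explicit positive definite matrices. Our benchmark is
\begin{equation}\label{eq:kstar}
\ks\eqdef\inf\left\{\kappa(L^TAL)\;:\;L\in\cG,\ \kappa(L)\le K\right\}\;\le\;K .
\end{equation}
If $A\succ0$, the constraint $\kappa(L)\le K$ does not affect the infimum. Indeed, $L=A^{-1/2}(A^{1/2}L)$ gives $\kappa(L)^2\le\kappa(A)\kappa(L^TAL)$, and this is at most $K^2$ for every $L$ that is no worse than the identity. Hence \eqref{eq:kstar} extends \eqref{eq:intro}.

\section{Sketch-and-Rescale}\label{sec:method}

Fix a target $\kappa\in[1,4K]$, an accuracy $\eps\in(0,\frac12]$ and a failure probability $\delta\in(0,\frac12]$. We use the parameters
\begin{equation}\label{eq:par}
\begin{gathered}
\ell=\log\frac{100nK}{\eps\delta},\qquad p=2\lceil\ell/\eps\rceil,\qquad R=10\ell,\qquad\mu=e^{-4\ell},\\
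q=\lceil3b(32pR)^2\rceil,\qquad\eta=\frac1{30p^2R},\qquad\gamma=\frac{\eta}{2R},\qquad T=\lceil3\ell/\gamma\rceil .
\end{gathered}
\end{equation}
Note that $\ell\ge6$, that $2\ell/\eps\le p\le3\ell/\eps$, and that $e^\ell\ge400\max\{nK,\,n/\eps,\,1/\delta\}$.

\subsection{Filtering viewpoint}
The two filters are the even functions
\[
u(x)\eqdef x^p,\qquad v(x)\eqdef\frac1{1+(\kappa x)^p}.
\]
They detect eigenvalues outside the window, since $u>1$ for $|x|>1$ and $v>\frac12$ for $|x|<1/\kappa$. Well inside the window they are negligible:
\begin{equation}\label{eq:inside}
e^{\eps/2}/\kappa\le|x|\le e^{-\eps/2}\quad\Longrightarrow\quad u(x),\,v(x)\le e^{-p\eps/2}\le e^{-\ell}.
\end{equation}
By Lemma~\ref{lem:poly} in the Appendix, there is a polynomial $\tilde v$ such that
\begin{equation}\label{eq:vt}
\begin{aligned}
&|\tilde v-v|\le\mu\ \text{ on }[0,2],&&\deg\tilde v=O(p\ell\sqrt\kappa)&&\text{(used if $A\succ0$), or}\\
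&|\tilde v-v|\le\mu\ \text{ on }[-2,2],&&\deg\tilde v=O(p\ell\kappa)&&\text{(used otherwise).}
\end{aligned}
\end{equation}
The method is stated as Algorithm~\ref{alg}. The matrices $M_k$ and $\hat G_k$ are never formed in full; see Section~\ref{sec:cases}.

\begin{algorithm}[h]
\caption{Sketch-and-Rescale}\label{alg}
\begin{algorithmic}[1]
\State \textbf{input:} symmetric invertible $A$, structure $(\cG,\cH)$, target $\kappa$
\State \textbf{parameters:} as in \eqref{eq:par}
\State \textbf{initialize:} $L_0=I$
\For{$k=0,1,\dots,T$}
\State Sample $\tilde S\in\R^{n\times q}$ with independent standard Gaussian entries
\State $U_k=u(M_k)\tilde S$, \quad $V_k=\tilde v(M_k)\tilde S$ \Comment{$M_k=L_k^TAL_k$}
\If{$k<T$}
\State $\hat G_k=\frac pq\left(U_kU_k^T-V_kV_k^T\right)+\mu\left(N_k-N_k^{-1}\right)$ \Comment{$N_k=L_k^TL_k$}
\State Choose $H_k\in\cH$ with $\|H_k\|\le1$ and $\dotprod{\hat G_k,H_k}=\|\hat G_k\|_{\cH}$
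\State $L_{k+1}=L_k\exp(-\eta H_k/2)$
\EndIf
\EndFor
\State \textbf{output:} accept $L_T$ if $Y\eqdef\frac1q\left(\|U_T\|_F^2+\|V_T\|_F^2\right)\le\frac1{10}$, and reject otherwise
\end{algorithmic}
\end{algorithm}

\subsection{Optimization viewpoint}
The method can also be read as stochastic steepest descent on a potential. With $u$ and $v$ evaluated at $e^s$, let
\[
h(s)\eqdef\tfrac12u^2-\log(1-v)-v .
\]
Since $du/ds=pu$ and $dv/ds=-pv(1-v)$, we have
\[
h'=p(u^2-v^2),\qquad h''=2p^2\left(u^2+v^2(1-v)\right).
\]
The expansion $-\log(1-v)-v=\sum_{j\ge2}v^j/j$ then gives
\begin{equation}\label{eq:h}
u^2+v^2\le2h,\qquad|h'|\le2ph,\qquad0\le h''\le4p^2h,\qquad h\le\tfrac12u^2+v^2\ \text{ if }v\le\tfrac12 .
\end{equation}
For $M=L^TAL$ and $N=L^TL$, define
\begin{equation}\label{eq:Psi}
\boxed{\ \Psi(L)\eqdef\sum_{i=1}^nh\big(\log|\lambda_i(M)|\big)+\mu\,\Tr{N+N^{-1}}\ }
\end{equation}
The second term keeps the factor bounded. Observe that $\Psi(LO)=\Psi(L)$ for orthogonal $O$.

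The asymmetry of $h$ is essential. It grows exponentially above the window, which keeps $\|M\|$ bounded. Below the window it grows only linearly, the slowest growth that convexity allows. Its derivative therefore saturates, and we never need to tell a small eigenvalue from a much smaller one. A barrier such as $\Tr{M^{-p}}$ would require solves with the current $M$.

\subsection{Equivalence}
We now show that $\hat G_k$ estimates the gradient of $\Psi$. The same computation yields convexity and smoothness with respect to the spectral norm.

\begin{lemma}\label{lem:deriv}
Let $f:\R\to(0,\infty)$ be smooth, with $|f'|\le\beta f$ and $0\le f''\le\beta^2f$ for some $\beta\ge1$. Let $M$ be symmetric and invertible, let $H$ be symmetric, and put
\[
M(t)=e^{tH/2}Me^{tH/2},\qquad\phi(t)=\sum_if\big(\log|\lambda_i(M(t))|\big).
\]
Then $\phi'(0)=\dotprod{f'(\log|M|),H}$ and, for all $t$,
\[
|\phi'(t)|\le\beta\|H\|\,\phi(t),\qquad0\le\phi''(t)\le3\beta^2\|H\|^2\phi(t).
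\]
\end{lemma}

\begin{proof}
Replacing $M$ by $M(t)$, we may take $t=0$. Work in an eigenbasis of $M$, and write $s_i=\log|\lambda_i|$ and $f_i=f(s_i)$. The function $g(x)=f(\log|x|)$ is smooth away from zero, and $\lambda_ig'(\lambda_i)=f'(s_i)$. Moreover,
\[
M'(0)_{ij}=\tfrac12(\lambda_i+\lambda_j)H_{ij},\qquad M''(0)_{ii}=\tfrac12\sum_j(\lambda_i+\lambda_j)H_{ij}^2 .
\]
Since $\phi(t)=\Tr{g(M(t))}$, we get $\phi'(0)=\sum_if'(s_i)H_{ii}$. This proves both claims about $\phi'$.

By the Daleckii--Krein formula for the derivative of a matrix function~\cite[Chapter V]{Bhatia97},
\[
\phi''(0)=\sum_ig'(\lambda_i)M''(0)_{ii}+\sum_{i,j}\frac{g'(\lambda_i)-g'(\lambda_j)}{\lambda_i-\lambda_j}\,M'(0)_{ij}^2 .
\]
Symmetrizing the first sum in $i$ and $j$ and collecting terms gives
\[
\phi''(0)=\sum_{i,j}c_{ij}H_{ij}^2,\qquad c_{ij}=\frac{f'(s_i)-f'(s_j)}2\cdot\frac{\lambda_i+\lambda_j}{\lambda_i-\lambda_j},
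\]
with $c_{ij}=f''(s_i)$ if $\lambda_i=\lambda_j$. The last fraction equals $\coth\frac{s_i-s_j}2$ if $\lambda_i\lambda_j>0$, and $\tanh\frac{s_i-s_j}2$ if $\lambda_i\lambda_j<0$. As $f'$ is nondecreasing, $c_{ij}\ge0$.

We claim that $c_{ij}\le\frac32\beta^2(f_i+f_j)$. This is clear if $s_i=s_j$, so let $r=|s_i-s_j|>0$. From $\tanh(r/2)\le\coth(r/2)\le1+2/r$ we obtain
\[
c_{ij}\le|f'(s_i)-f'(s_j)|\left(\tfrac12+\tfrac1r\right).
\]
If $r\ge1/\beta$, the right hand side is at most $\beta(f_i+f_j)(\frac12+\beta)$. If $r<1/\beta$, we use that $\log f$ is $\beta$-Lipschitz. Between $s_i$ and $s_j$ this gives $f\le e^{\beta r/2}\sqrt{f_if_j}\le f_i+f_j$, so the right hand side is at most $\beta^2(f_i+f_j)(\frac r2+1)$. The claim holds in both cases. Hence
\[
\phi''(0)\le3\beta^2\sum_if_i\,(H^2)_{ii}\le3\beta^2\|H\|^2\phi(0).\qedhere
\]
\end{proof}

Both terms of \eqref{eq:Psi} are covered by the lemma with $\beta=2p$: take $f=h$ for the matrix $M$, and $f(s)=\mu(e^s+e^{-s})$ for the matrix $N$. Thus $t\mapsto\Psi(Le^{tH/2})$ is convex, and its derivative at zero is $\dotprod{G,H}$, where
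\begin{equation}\label{eq:G}
G\eqdef p\left(u(M)^2-v(M)^2\right)+\mu\left(N-N^{-1}\right).
\end{equation}
If $\|H\|\le1$, its second derivative on $[-\eta,0]$ is at most $12p^2e^{2p\eta}\Psi(L)\le20p^2\Psi(L)$. Therefore
\begin{equation}\label{eq:smooth}
\Psi(Le^{-\eta H/2})\le\Psi(L)-\eta\dotprod{G,H}+10p^2\eta^2\Psi(L).
\end{equation}
We write $\Psi_k$ and $G_k$ for the potential and its gradient at $L_k$.

\begin{lemma}\label{lem:sketch}
If $\Psi_k\le e^{3\ell}$, then $\Tr{u(M_k)^2+\tilde v(M_k)^2}\le2\Psi_k+3n\mu$ and, for $k<T$,
\[
\E{\|\hat G_k-G_k\|_{\cH}\;\middle|\;L_k}\le\frac{\Psi_k}{16R}+\frac{e^{-\ell}}{2R}.
\]
\end{lemma}

\begin{proof}
We have $\|M_k\|^{2p}\le2\Psi_k\le e^{4\ell}$ and $p\ge4\ell$, so $\|M_k\|\le2$. Hence \eqref{eq:vt} applies on the spectrum of $M_k$, and $\|\tilde v(M_k)^2-v(M_k)^2\|_*\le3n\mu$. The trace bound now follows from \eqref{eq:h}.

Given $L_k$, the columns of $U_k$ are independent $\mathcal N(0,u(M_k)^2)$ vectors, and those of $V_k$ are independent $\mathcal N(0,\tilde v(M_k)^2)$ vectors. By \eqref{eq:b} and the triangle inequality, the expected error is at most
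\[
p\sqrt{3b/q}\,(2\Psi_k+3n\mu)+3np\mu\le\frac{\Psi_k}{16R}+4np\mu .
\]
Finally, $8npR\mu\le240(n/\eps)\ell^2e^{-4\ell}\le e^{-\ell}$.
\end{proof}

\section{Convergence}\label{sec:conv}

\subsection{Expected decrease of the potential}
We first check that the potential starts moderately large, and that it can be made very small when the target is attainable.

\begin{lemma}\label{lem:ends}
Assume \eqref{eq:normal}. Then $\Psi_0\le e^{2\ell}/2$. If $\kappa>e^\eps\ks$, there is $L_\star\in\cG$ such that $\Psi(L_\star)\le e^{-\ell}$ and the eigenvalues of $L_\star^TL_\star$ lie in $[e^{-3\ell},e^{3\ell}]$.
\end{lemma}

\begin{proof}
Each eigenvalue of $A$ contributes at most $\frac12+\log(1+K^p)$ to $\Psi_0$, and the second term of \eqref{eq:Psi} equals $2n\mu$. Thus $\Psi_0\le np\ell\le3(n/\eps)\ell^2\le e^{2\ell}/2$.

Choose $L_\star\in\cG$ with $\kappa(L_\star)\le K$ such that $M_\star=L_\star^TAL_\star$ has $\kappa(M_\star)\le e^{-\eps}\kappa$. The group contains all positive multiples of $I$, so we may assume $\|M_\star\|=e^{-\eps/2}$. Then \eqref{eq:inside} applies to every eigenvalue of $M_\star$, and by \eqref{eq:h} the first term of $\Psi(L_\star)$ is at most $\frac32ne^{-2\ell}$.

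Next, \eqref{eq:normal} gives $\|L_\star\|^2\ge\|M_\star\|\ge\frac12$ and $\sigma_{\min}(L_\star)^2\le K\|M_\star\|\le K$. Since $\kappa(L_\star)\le K$, the eigenvalues of $L_\star^TL_\star$ lie in $[1/(2K^2),K^3]\subset[e^{-3\ell},e^{3\ell}]$. The second term of $\Psi(L_\star)$ is therefore at most $2nK^3\mu$. As $e^\ell\ge400nK$, the two terms sum to at most $e^{-\ell}$.
\end{proof}

\begin{proposition}\label{prop:step}
Assume \eqref{eq:normal} and $\kappa>e^\eps\ks$. If $k<T$ and $\Psi_k\le e^{3\ell}$, then
\begin{equation}\label{eq:step}
\E{\Psi_{k+1}\mid L_k}\le(1-\gamma)\Psi_k+4\gamma e^{-\ell}.
\end{equation}
\end{proposition}

\begin{proof}
Take $L_\star$ from Lemma~\ref{lem:ends}. Since $L_k^{-1}L_\star\in\cG$, the matrix
\[
H_\star=\log\left(L_k^{-1}L_\star L_\star^TL_k^{-T}\right)
\]
belongs to $\cH$. The bound $\mu\,\Tr{N_k+N_k^{-1}}\le e^{3\ell}$ places the eigenvalues of $N_k$ in $[e^{-7\ell},e^{7\ell}]$. Hence $\|H_\star\|\le10\ell=R$. Furthermore $L_ke^{H_\star}L_k^T=L_\star L_\star^T$, so $L_ke^{H_\star/2}=L_\star O$ for an orthogonal $O$. By convexity,
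\[
e^{-\ell}\ge\Psi(L_ke^{H_\star/2})\ge\Psi_k+\dotprod{G_k,H_\star}\ge\Psi_k-R\|G_k\|_{\cH}.
\]
The choice of $H_k$ gives $\dotprod{G_k,H_k}\ge\|G_k\|_{\cH}-2\|\hat G_k-G_k\|_{\cH}$. Combining these two inequalities with Lemma~\ref{lem:sketch}, we obtain
\[
\E{\dotprod{G_k,H_k}\mid L_k}\ge\frac1R\left(\frac78\Psi_k-2e^{-\ell}\right).
\]
We insert this into \eqref{eq:smooth} and use $10p^2\eta=1/(3R)$:
\[
\E{\Psi_{k+1}\mid L_k}\le\Psi_k-\frac\eta R\left(\Big(\frac78-\frac13\Big)\Psi_k-2e^{-\ell}\right).
\]
Since $\frac78-\frac13\ge\frac12$ and $\eta/R=2\gamma$, this implies \eqref{eq:step}.
\end{proof}

\subsection{Complexity for a given target}

\begin{theorem}\label{thm:target}
Algorithm~\ref{alg} has the following properties.
\begin{enumerate}
\item It uses $O(b\sqrt\kappa\,\ell^{11}/\eps^5)$ products if $A\succ0$, and $O(b\kappa\,\ell^{11}/\eps^5)$ products otherwise.
\item The probability that it accepts an $L_T$ with $\kappa(L_T^TAL_T)>\kappa$ is at most $\delta$. This does not require \eqref{eq:normal}.
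\item If \eqref{eq:normal} holds and $\kappa>e^\eps\ks$, it rejects with probability at most $\delta$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. The number of products is at most $(T+1)\,q\,(p+\deg\tilde v)$, where $T=O(\ell^5/\eps^2)$ and $q=O(b\ell^4/\eps^2)$. Now use \eqref{eq:vt}.

2. Condition on $L_T$ and suppose that $\kappa(M_T)>\kappa$. Then $M_T$ has an eigenvalue $\lambda$ with $|\lambda|>1$ or $|\lambda|<1/\kappa$. In the first case $u(\lambda)^2\ge1$. In the second case $\tilde v(\lambda)^2\ge(\frac12-\mu)^2\ge\frac15$. If $z$ is a corresponding unit eigenvector, then $Y\ge\|\tilde S^Tz\|^2/(5q)$. The last sketch is independent of $L_T$, so the probability of acceptance is at most $\Prob{\chi_q^2\le q/2}\le e^{-q/16}\le\delta$.

3. Let $\tau$ be the first $k$ with $\Psi_k>e^{3\ell}$, and let $\tau=\infty$ if there is none. Before time $\tau$, each iteration increases the expected potential by at most $4\gamma e^{-\ell}$. Hence
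\[
\E{\Psi_{\min\{\tau,T\}}}\le\Psi_0+4\gamma Te^{-\ell}\le\tfrac12e^{2\ell}+16\ell e^{-\ell}\le e^{2\ell},
\]
and Markov's inequality gives $\Prob{\tau\le T}\le e^{-\ell}$.

Put $a_k=\E{\Psi_k\mathbf 1_{\tau>k}}$. Proposition~\ref{prop:step} shows that $a_{k+1}\le(1-\gamma)a_k+4\gamma e^{-\ell}$, so
\[
a_T\le e^{-\gamma T}\Psi_0+4e^{-\ell}\le5e^{-\ell}.
\]
By the trace bound of Lemma~\ref{lem:sketch}, $\E{Y\mathbf 1_{\tau>T}}\le2a_T+3n\mu\le11e^{-\ell}$. Therefore $\Prob{Y>\frac1{10}}\le111e^{-\ell}\le\delta$.
\end{proof}

\subsection{Complexity without knowledge of the optimum}

\begin{theorem}\label{thm:main}
Let $A$ be symmetric and satisfy \eqref{eq:normal}, let $(\cG,\cH)$ have sketch dimension $b$, and let $\eps,\delta\in(0,\frac12]$. There is an algorithm which, with probability at least $1-\delta$, returns $L\in\cG$ with
\[
\kappa(L^TAL)\le(1+\eps)\ks
\]
after
\[
O\left(\frac{b\sqrt{\ks}}{\eps^5}\log^{12}\frac{nK}{\eps\delta}\right)
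\]
products if $A\succ0$. For general symmetric $A$ the same holds with $\ks$ in place of $\sqrt{\ks}$.
\end{theorem}

\begin{proof}
We call Algorithm~\ref{alg} repeatedly with accuracy $\eps/4$, using failure probability $\delta/(4j^2)$ in the $j$th call. With probability at least $1-\delta$, neither of the errors in Theorem~\ref{thm:target} ever occurs. We argue on this event.

Try $\kappa=2,4,8,\dots$ until some value $\kappa_+$ is accepted, and set $\kappa_-=\kappa_+/2$. Either $\kappa_-=1$ or $\kappa_-$ was rejected. In both cases $\kappa_-\le e^{\eps/4}\ks$, and so $\kappa_+\le4\ks\le4K$. Next, test $\sqrt{\kappa_-\kappa_+}$, and let it replace $\kappa_+$ if it is accepted and $\kappa_-$ if it is rejected. After $O(\log(1/\eps))$ such tests we have $\kappa_+\le e^{\eps/4}\kappa_-$. The last accepted factor then satisfies
\[
\kappa(L^TAL)\le\kappa_+\le e^{\eps/2}\ks\le(1+\eps)\ks .
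\]
There are $O(\log(K/\eps))$ calls in total, each with a target of at most $4\ks$.
\end{proof}

\section{Specific Preconditioners}\label{sec:cases}

For each structure we have to bound the sketch dimension and explain how $H_k$ is computed. We use twice that a vector $s\sim\mathcal N(0,W)$ satisfies
\begin{equation}\label{eq:fourth}
\E{\|s\|^4}=\Tr{W}^2+2\,\Tr{W^2}\le3\,\Tr{W}^2 .
\end{equation}

\subsection{Diagonal and block diagonal preconditioners}\label{sec:block}
Partition the coordinates into blocks of size at most $b$. Let $\cG$ and $\cH$ consist of the invertible and the symmetric block diagonal matrices, respectively. These clearly form a structure. Write $G_{[j]}$ for the $j$th diagonal block of $G$. Then $\|G\|_{\cH}=\sum_j\|G_{[j]}\|_*$, and the maximum in its definition is attained at $H_{[j]}=\operatorname{sign}(G_{[j]})$.

\begin{proposition}\label{prop:block}
This structure has sketch dimension $b$.
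\end{proposition}

\begin{proof}
Let $\Delta=\frac1qUU^T-W$. Its $j$th block is an average of $q$ independent centered matrices, so \eqref{eq:fourth} gives $\E{\|\Delta_{[j]}\|_F^2}\le3\,\Tr{W_{[j]}}^2/q$. Now use $\|\Delta_{[j]}\|_*\le\sqrt b\,\|\Delta_{[j]}\|_F$ and sum over $j$.
\end{proof}

Applying $L_k$ or $L_k^T$ to a vector costs $O(nb)$ operations. Forming the diagonal blocks of $\hat G_k$ and updating $L_k$ costs $O(nbq+nb^2)$. The overhead is thus $O(nb)$ operations per product.

\begin{corollary}\label{cor:solve}
Let $A\succ0$ be given explicitly, with no bound on its norm or condition number. With probability at least $1-\delta$, a $(1+\eps)$-optimal block diagonal preconditioner can be computed in
\[
O\left(\big(\nnz(A)+nb\big)\,\frac{b\sqrt{\ks}}{\eps^5}\log^{12}\frac{n\ks}{\eps\delta}\right)
\]
operations. In particular, with $\ks$ as in \eqref{eq:intro}, the system $Ax=y$ can be solved to relative error $\zeta$ in the $A$-norm in
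\[
O\left(\nnz(A)\sqrt{\ks}\left(\log^{12}\frac{2n\ks}{\delta}+\log\frac1\zeta\right)\right)
\]
operations.
\end{corollary}

\begin{proof}
Apply block Jacobi scaling implicitly, so that the diagonal blocks of $A$ are identities. This does not change $\ks$. For every $\kappa'>\ks$ there is a block diagonal $D$ with $A\preceq D\preceq\kappa'A$. Taking diagonal blocks in the first inequality gives $I\preceq D$, and hence $\|A^{-1}\|\le\ks$. Also $\|A\|\le\Tr{A}=n$. Thus $A/n$ satisfies \eqref{eq:normal} with $K=2n\kappa$ whenever $\kappa\ge\ks$.

Run the search from Theorem~\ref{thm:main} on $A/n$, with $K=2n\kappa$ in the call with target $\kappa$. That proof needs \eqref{eq:normal} only for targets above $\ks$, so it applies unchanged. For the last claim, take $b=1$ and $\eps=\frac12$, and run the preconditioned conjugate gradient method.
\end{proof}

\subsection{Kronecker product preconditioners}\label{sec:kron}
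Let $n=n_1\cdots n_r$, and let $\cG$ consist of the products $L^{(1)}\otimes\dots\otimes L^{(r)}$ of invertible factors of sizes $n_1,\dots,n_r$. Write $\iota_j(X)=I\otimes\dots\otimes X\otimes\dots\otimes I$, with $X$ in position $j$. Let $\cH$ consist of the sums $H=\sum_j\iota_j(X_j)$ with symmetric $X_j$. This is a structure because $e^H=e^{X_1}\otimes\dots\otimes e^{X_r}$. In this subsection $G_{[j]}$ denotes the partial trace, defined by $\dotprod{G_{[j]},X}=\dotprod{G,\iota_j(X)}$.

\begin{proposition}
We have $\|G\|_{\cH}=\max_j\|G_{[j]}\|_*$, and the structure has sketch dimension $b=\sum_jn_j$.
\end{proposition}

\begin{proof}
The extreme eigenvalues of $H$ are the sums of the extreme eigenvalues of the $X_j$. By moving multiples of the identity into $X_1$, we can arrange that $\lambda_{\max}(X_j)=-\lambda_{\min}(X_j)$ for $j\ge2$. Then $\|H\|=\sum_j\|X_j\|$, and so $\dotprod{G,H}\le\|H\|\max_j\|G_{[j]}\|_*$. Equality holds for $H=\iota_j(\operatorname{sign}(G_{[j]}))$ with a maximizing index $j$.

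A partial trace of $ss^T$ is positive semidefinite with trace $\|s\|^2$, so its Frobenius norm is at most $\|s\|^2$. For $\Delta=\frac1qUU^T-W$, it follows from \eqref{eq:fourth} that
\[
\E{\|\Delta\|_{\cH}^2}\le\sum_jn_j\,\E{\|\Delta_{[j]}\|_F^2}\le\frac{3b}{q}\,\Tr{W}^2.\qedhere
\]
\end{proof}

Each iteration changes one factor, and the overhead is again $O(nb)$ operations per product. Theorem~\ref{thm:main} gives a globally $(1+\eps)$-optimal Kronecker preconditioner.

\subsection{Two-sided scaling}\label{sec:two}
Let $B$ be any square matrix with $\|B\|\le1$ and $\|B^{-1}\|\le K$. For invertible diagonal $D_1$ and $D_2$, set
\[
A=\begin{pmatrix}0&B\\B^T&0\end{pmatrix},\qquad L=\begin{pmatrix}D_1&0\\0&D_2\end{pmatrix},\qquad\text{so that}\qquad\kappa(L^TAL)=\kappa(D_1BD_2).
\]
We may multiply $D_1$ by a scalar so that $\|D_1\|=\|D_2\|$. Hence $\ks$ in \eqref{eq:kstar} is the infimum of $\kappa(D_1BD_2)$ over all row and column scalings with $\kappa(D_1),\kappa(D_2)\le K$. By Theorem~\ref{thm:main}, scalings with $\kappa(D_1BD_2)\le(1+\eps)\ks$ can be found with $\Ot(\ks/\eps^5)$ products with $B$ and $B^T$.

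\section{A Matching Lower Bound}\label{sec:lower}

In this section $\ks$ refers to diagonal scaling, as in \eqref{eq:intro}.

\begin{theorem}\label{thm:lower}
For every $\alpha\ge1$ there is $c_\alpha>0$ such that the following holds for all sufficiently large $\kappa$. Suppose that, for every $A\succ0$ with $\ks\le\kappa$, a randomized algorithm makes at most $m$ products and returns with probability at least $2/3$ a diagonal $L$ with $\kappa(L^TAL)\le\alpha\ks$. Then $m\ge c_\alpha\sqrt\kappa$.
\end{theorem}

We use three known facts about a $d\times d$ standard Gaussian matrix $\Gamma$, where $d\ge2$.
\begin{enumerate}
\item[(F1)] $\Prob{\|\Gamma\|>3\sqrt d}\le e^{-d/2}$; see \cite{DS01}.
\item[(F2)] There are absolute constants $c_1>0$ and $c_2\ge1$ such that $c_1x\le\Prob{\sigma_{\min}(\Gamma)\le x/\sqrt d}\le c_2x$ for $0<x\le1$; see \cite{Edelman88,Szarek91}.
\item[(F3)] Let a deterministic algorithm multiply $\Gamma\Gamma^T$ by $m<d$ adaptively chosen orthonormal vectors. Complete these to an orthonormal basis by a fixed rule. In this basis, the Schur complement of the leading $m\times m$ block of $\Gamma\Gamma^T$ is independent of the queries and answers. It is distributed as $\tilde\Gamma\tilde\Gamma^T$, where $\tilde\Gamma$ is a $(d-m)\times(d-m)$ standard Gaussian matrix; see \cite{BHSW20}.
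\end{enumerate}
Braverman, Hazan, Simchowitz and Woodworth~\cite{BHSW20} used (F3) to show that the least eigenvalue is hard to estimate. We couple several of their instances so that a scaling can favor only a few of them. A good scaling must then identify the worst conditioned ones.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $r$ be a large constant, to be chosen in terms of $\alpha$, and let $d$ be a large multiple of $4$. Take independent Gaussian matrices $\Gamma_1,\dots,\Gamma_r$ and set $W_j=\Gamma_j\Gamma_j^T/(9d)$. For $z=(x_1,y_1,\dots,x_r,y_r)$ with $x_j,y_j\in\R^d$, put $s_j=x_j+y_j$ and $t_j=x_j-y_j$. Define $A\succ0$ by
\[
z^TAz=\Big\|\sum_js_j\Big\|^2+\sum_j\|s_j\|^2+\sum_jt_j^TW_jt_j .
\]

\emph{A good scaling exists.} Let $\theta_j=\lambda_{\min}(W_j)$, $\Theta=\sum_j1/\theta_j$ and $a_j=\Theta\theta_j$. Then $a_j\ge1$ and $\sum_j1/a_j=1$. By Cauchy--Schwarz, $\|\sum_js_j\|^2\le\sum_ja_j\|s_j\|^2$. If $\|W_j\|\le1$ for all $j$, it follows that
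\[
\frac1\Theta\sum_ja_j\left(\|s_j\|^2+\|t_j\|^2\right)\le z^TAz\le2\sum_ja_j\left(\|s_j\|^2+\|t_j\|^2\right).
\]
Since $\|s_j\|^2+\|t_j\|^2=2\|x_j\|^2+2\|y_j\|^2$, the outer quadratic forms are diagonal. Hence $\ks\le2\Theta$.

By (F2), the variables $\xi_j=1/(9d^2\theta_j)$ satisfy $\Prob{\xi_j>w}\le c_2/\sqrt w$ for all $w>0$. Take $w=(100c_2r)^2$. With probability at least $0.99$ no $\xi_j$ exceeds $w$, and
\[
\E{\sum_j\min\{\xi_j,w\}}\le2rc_2\sqrt w=200c_2^2r^2 .
\]
Markov's inequality and (F1) now give an absolute constant $C$ such that, for large $d$,
\begin{equation}\label{eq:good}
\Prob{\ks\le Cr^2d^2}\ge0.9 .
\end{equation}

\emph{What the algorithm sees.} Consider a deterministic algorithm that makes at most $d/2$ products. A product with $A$ can be computed from one product with each $W_j$. After orthogonalizing and padding, we may assume that exactly $d/2$ orthonormal vectors are queried for each $j$. We call all these queries and answers the transcript.

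Let $\Sigma_j$ be the Schur complement of $\Gamma_j\Gamma_j^T$ described in (F3). Apply (F3) conditionally on $(\Gamma_i)_{i\ne j}$. It shows that $\Sigma_j$ is independent of the pair formed by the transcript and $(\Gamma_i)_{i\neq j}$, and this pair determines every other $\Sigma_i$. So $\Sigma_1,\dots,\Sigma_r$ and the transcript are mutually independent. By block elimination, the transcript determines matrices $E_j\in\R^{d\times d/2}$ with
\begin{equation}\label{eq:elim}
E_j^TW_jE_j=\frac{\Sigma_j}{9d},\qquad E_j^TE_j\succeq I .
\end{equation}
Explicitly, in the basis of (F3), the upper block of $E_j$ is $-(W_j)_{11}^{-1}(W_j)_{12}$ and its lower block is $I$.

\emph{The output neglects most blocks.} Condition on the transcript, which fixes the output $L$. Let $D$ be a positive multiple of $(LL^T)^{-1}$, and let $D_j$ be its $d\times d$ block acting on $x_j$. Choose the multiple so that
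\begin{equation}\label{eq:budget}
\max_{1\le i\le d}\ \sum_{j=1}^r\frac1{(D_j)_{ii}}=1 .
\end{equation}
Then $D$ is also fixed by the transcript. For a maximizing $i$, the vector with $x_j=e_i/(D_j)_{ii}$ and $y_j=0$ has $z^TDz=1$ and $z^TAz\ge1$. Therefore
\begin{equation}\label{eq:ratio}
\kappa(L^TAL)\ge\max_{z\ne0}\frac{z^TDz}{z^TAz}.
\end{equation}
By \eqref{eq:budget}, at least $r/2$ indices $j$ satisfy $\Tr{D_j^{-1}}\le2d/r$. Fix such a $j$. At most $d/4$ diagonal entries of $D_j$ are smaller than $r/8$. The vectors $g\in\R^{d/2}$ for which $E_jg$ vanishes on these coordinates form a subspace of dimension at least $d/4$. On this subspace, $g^TE_j^TD_jE_jg\ge\frac r8\|g\|^2$ by \eqref{eq:elim}. So at least half of the eigenvalues of $E_j^TD_jE_j$ are at least $r/8$.

\emph{Some neglected block is badly conditioned.} Let $g_j$ be a unit eigenvector of $\Sigma_j$ for its least eigenvalue. Up to sign, it is uniform on the sphere and independent of that eigenvalue. Its squared projection onto a fixed subspace of half the dimension is at least $\frac12$ with probability $\frac12$. Put $a=12/c_1$ and assume $r\ge a$. By (F2), the event
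\[
g_j^TE_j^TD_jE_jg_j\ge\frac r{16}\qquad\text{and}\qquad\lambda_{\min}(\Sigma_j)\le\frac{2a^2}{r^2d}
\]
has probability at least $c_1a/(2r)=6/r$. These events are independent for the indices $j$ under consideration, so one of them occurs with probability at least $1-e^{-3}\ge0.9$.

For that $j$, take $x_j=-y_j=E_jg_j/2$ and set all other components of $z$ to zero. Then $z^TDz\ge r/64$, while $z^TAz\le2a^2/(9r^2d^2)$ by \eqref{eq:elim}. By \eqref{eq:ratio}, there is an absolute constant $c>0$ with
\begin{equation}\label{eq:bad}
\Prob{\kappa(L^TAL)\ge c\,r^3d^2}\ge0.9 .
\end{equation}
Conditioning on the random seed extends \eqref{eq:bad} to randomized algorithms.

\emph{Conclusion.} Choose $r\ge a$ with $cr>\alpha C$, and let $d$ be the largest multiple of $4$ with $Cr^2d^2\le\kappa$. If $m\le d/2$, then \eqref{eq:good} and \eqref{eq:bad} show that, with probability at least $0.8$, both $\ks\le\kappa$ and $\kappa(L^TAL)>\alpha\ks$. The assumed guarantee bounds this probability by $1/3$. Hence $m>d/2\ge c_\alpha\sqrt\kappa$.
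\end{proof}

On the event used for \eqref{eq:good} we also have $\kappa(A)\le(r+1)\Theta=O(\kappa)$, and $n=2rd=O(\sqrt\kappa)$. So on these instances Theorems~\ref{thm:main} and~\ref{thm:lower} differ only by a power of $\log\kappa$.

\section{Conclusion}
Up to logarithmic factors, $\sqrt{\ks}$ products are necessary and sufficient for finding a diagonal scaling within a constant factor of the optimum. The upper bound comes from sketching through the current factor, together with a potential whose gradient can be sketched without inverting the current matrix. It extends to every structure in the sense of Definition~\ref{def:structure}, at the price of the sketch dimension.

The results are theoretical. We have not optimized the constants or the powers of $\ell$ and $1/\eps$, which are too large for direct use, and we report no experiments or rounding error analysis. We do not know whether the product $b\sqrt{\ks}$ is optimal for large blocks. Reweighting the rows of a tall matrix, which is also treated in~\cite{JLMSST23}, is not a congruence of an invertible matrix and is not covered by our analysis.

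\begin{thebibliography}{99}\small
\bibitem{AK07} S. Arora and S. Kale. A combinatorial, primal-dual approach to semidefinite programs. \emph{STOC}, 2007.
\bibitem{Bauer63} F. L. Bauer. Optimally scaled matrices. \emph{Numer. Math.} 5 (1963).
\bibitem{Bhatia97} R. Bhatia. \emph{Matrix Analysis}. Springer, 1997.
\bibitem{BM94} R. D. Braatz and M. Morari. Minimizing the Euclidean condition number. \emph{SIAM J. Control Optim.} 32 (1994).
\bibitem{BHSW20} M. Braverman, E. Hazan, M. Simchowitz and B. Woodworth. The gradient complexity of linear regression. \emph{COLT}, 2020.
\bibitem{BFGOWW19} P. B\"urgisser, C. Franks, A. Garg, R. Oliveira, M. Walter and A. Wigderson. Towards a theory of non-commutative optimization: geodesic first and second order methods for moment maps and polytopes. \emph{FOCS}, 2019.
\bibitem{DS01} K. R. Davidson and S. J. Szarek. Local operator theory, random matrices and Banach spaces. In \emph{Handbook of the Geometry of Banach Spaces}, vol. 1, 2001.
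\bibitem{Demmel23} J. Demmel. Nearly optimal block-Jacobi preconditioning. \emph{SIAM J. Matrix Anal. Appl.} 44 (2023).
\bibitem{DB17} S. Diamond and S. Boyd. Stochastic matrix-free equilibration. \emph{J. Optim. Theory Appl.} 172 (2017).
\bibitem{DET25} M. L. Do\u{g}an, A. Erg\"ur and E. Tsigaridas. Optimal preconditioning is a geodesically convex optimization problem. Preprint, 2025.
\bibitem{Edelman88} A. Edelman. Eigenvalues and condition numbers of random matrices. \emph{SIAM J. Matrix Anal. Appl.} 9 (1988).
\bibitem{FS55} G. E. Forsythe and E. G. Straus. On best conditioned matrices. \emph{Proc. Amer. Math. Soc.} 6 (1955).
\bibitem{GCYU} W. Gao, Y.-C. Chu, Y. Ye and M. Udell. Gradient methods with online scaling. \emph{COLT}, 2025.
\bibitem{GR16} R. M. Gower and P. Richt\'arik. Randomized quasi-Newton updates are linearly convergent matrix inversion algorithms. arXiv:1602.01768, 2016.
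\bibitem{JLMSST23} A. Jambulapati, J. Li, C. Musco, K. Shiragur, A. Sidford and K. Tian. Structured semidefinite programming for recovering structured preconditioners. \emph{NeurIPS}, 2023.
\bibitem{KLOS14} J. A. Kelner, Y. T. Lee, L. Orecchia and A. Sidford. An almost-linear-time algorithm for approximate max flow in undirected graphs, and its multicommodity generalizations. \emph{SODA}, 2014.
\bibitem{KPSH23} F. Kunstner, V. S. Portella, M. Schmidt and N. Harvey. Searching for optimal per-coordinate step-sizes with multidimensional backtracking. \emph{NeurIPS}, 2023.
\bibitem{Li18} X.-L. Li. Preconditioned stochastic gradient descent. \emph{IEEE Trans. Neural Netw. Learn. Syst.} 29 (2018).
\bibitem{QGHYZ} Z. Qu, W. Gao, O. Hinder, Y. Ye and Z. Zhou. Optimal diagonal preconditioning. arXiv:2209.00809, 2022.
\bibitem{SO90} R. S. Sezginer and M. L. Overton. The largest singular value of $e^XA_0e^{-X}$ is convex on convex sets of commuting matrices. \emph{IEEE Trans. Automat. Control} 35 (1990).
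\bibitem{Sherman13} J. Sherman. Nearly maximum flows in nearly linear time. \emph{FOCS}, 2013.
\bibitem{Szarek91} S. J. Szarek. Condition numbers of random matrices. \emph{J. Complexity} 7 (1991).
\bibitem{Trefethen13} L. N. Trefethen. \emph{Approximation Theory and Approximation Practice}. SIAM, 2013.
\bibitem{vdS69} A. van der Sluis. Condition numbers and equilibration of matrices. \emph{Numer. Math.} 14 (1969).
\end{thebibliography}

\section{Appendix: The Polynomial Filter}

\begin{lemma}\label{lem:poly}
Let $a\ge1$, let $r\ge2$ be even, and let $0<\mu<1$. There is an even polynomial of degree $O(ar\log(ar/\mu))$ that is within $\mu$ of $f(y)=1/(1+(ay)^r)$ on $[-1,1]$. Consequently, polynomials satisfying \eqref{eq:vt} exist.
\end{lemma}

\begin{proof}
Let $y$ be complex with $|\operatorname{Im}y|\le1/(2ar)$, and put $z=ay$. If $|z|\le\frac12$, then $|1+z^r|\ge\frac34$. Otherwise, the angle between $z$ and the real axis is at most $\arcsin(1/r)\le\pi/(2r)$. As $r$ is even, this gives $\operatorname{Re}z^r\ge0$ and $|1+z^r|\ge1$. So $f$ is analytic and bounded by $\frac43$ on this strip.

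The strip contains the Bernstein ellipse with parameter $\varrho=1+1/(2ar)$. By \cite[Theorem 8.2]{Trefethen13}, the Chebyshev series of $f$ truncated at degree $m$ has error at most $\frac83\varrho^{-m}/(\varrho-1)$ on $[-1,1]$. The truncation is even because $f$ is. This proves the first claim.

For the interval $[-2,2]$, substitute $x=2y$ and take $a=2\kappa$ and $r=p$. For the interval $[0,2]$, substitute $x=2y^2$ and take $a=\sqrt{2\kappa}$ and $r=2p$; an even polynomial in $y$ is then a polynomial in $x$. In both cases $\log(ar/\mu)=O(\ell)$, because $\kappa\le4K$.
\end{proof}

\end{document}
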